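\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cT}{\mathcal T}
\newcommand{\wI}{\widetilde I}
\newcommand{\wh}{\widehat}
\newcommand{\mf}{\mathfrak}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
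\DeclareMathOperator{\pord}{pord}

\begin{document}

\title[Jacquet modules of generic representations]{Jacquet modules and exceptional poles for irreducible generic representations of quasi-split real groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be an irreducible generic representation of a quasi-split real reductive group, and let $P=MU$ be a parabolic subgroup. We prove that the multiplicity of a generic representation of $M$ in $H_i(\mf u,\pi)$ is given by the weight filtration on the cohomology of a variety attached to the Langlands parameter of $\pi$. The result holds in every degree and at every infinitesimal character. It determines the $\mf n$-homology of $\pi$, and all embeddings of $\pi$ into representations induced from irreducible ones. For $\GL_n(\R)$, we deduce a formula for the poles of the Rankin--Selberg $L$-function of an arbitrary generic pair in terms of the exceptional poles of its derivatives.
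\end{abstract}
\maketitle

\section{Introduction}

Over a non-archimedean local field, Jacquet modules can often be read off from Langlands parameters. For generic representations of $\GL_n$ this is part of the Bernstein--Zelevinsky theory of derivatives \cite{BZ77}, on which Cogdell and Piatetski-Shapiro \cite{CPS17} based their computation of Rankin--Selberg $L$-functions by exceptional poles. For Iwahori-spherical representations, Kazhdan and Lusztig \cite{KL87} realized the Jacquet modules of standard modules in the homology of the variety of Borel subgroups fixed by the parameter.

Over $\R$ the Jacquet functor is not exact, and one has to consider all the modules
\[
J_i^P(\pi)=H_i(\mf u,\pi)\otimes\delta_P^{-1/2},\qquad i\geq0 .
\]
Hecht and Schmid \cite{HS83} related their alternating sum to the character of $\pi$. The individual terms are finer invariants, and it is $J_0^P(\pi)$ that controls embeddings and derivatives. Chang and Cogdell \cite{CC99} computed it for generic representations of $\GL_n(\R)$ and $\GL_n(\C)$ in \emph{general position}. Their result underlies Chai's archimedean derivatives \cite{Cha15}, and the expressions for Rankin--Selberg and Asai $L$-functions found by Jo, Nadimpalli and Yadav \cite{JNY26} and by Yadav \cite{Yad26}. These expressions also assume general position, which excludes every cohomological representation when $n\geq3$. For arbitrary $\pi$, the derivatives are Casselman--Wallach representations \cite{WZ25}, and $J_i^P$ commutes with smooth globalization \cite{XY26}. These results do not identify the constituents.

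We determine the generic constituents for all quasi-split groups. Let $G$ be a connected quasi-split reductive group over $\R$; complex groups are included by restriction of scalars. Let $\pi$ be an irreducible generic representation of $G(\R)$ with Langlands parameter $\phi$. Write $\phi(z)=z^\lambda\bar z^\mu$ for $z\in\C^\times$, and put $y=\exp(\pi i\lambda)\phi(j)$, as in \cite{ABV92}. Every fixed point of $y$ on $\wh G/\wh P$ determines an irreducible generic representation $\sigma$ of $M(\R)$, by projection to the Levi quotient (Definition~\ref{def:Y}). This gives a partition
\[
(\wh G/\wh P)^y=\bigsqcup_\sigma Y_\sigma
\]
into smooth locally closed subvarieties. The component group $A_\phi$ of the centralizer of $\phi$ acts on their cohomology. Let $\gr^W$ refer to Deligne's weight filtration.

\begin{thm}\label{main}
For every standard parabolic subgroup $P=MU$, every irreducible generic representation $\sigma$ of $M(\R)$, and every $i\geq0$,
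\[
[J_i^P(\pi):\sigma]=\sum_{k\geq0}\dim\gr^W_{k+i}H^k(Y_\sigma,\C)^{A_\phi}.
\]
If $P=B=TN$ is the Borel subgroup, there is an isomorphism of $T(\R)$-modules
\[
J_i^B(\pi)\cong\bigoplus_\chi\ \chi\otimes\bigoplus_{k\geq0}\gr^W_{k+i}H^k(Y_\chi,\C)^{A_\phi}.
\]
Here the compact part of $T(\R)$ acts trivially on the cohomology. An element $\xi\in X^*(\wh T)\otimes\C$ of the Lie algebra of the split part acts by cup product with $c_1(\xi)\in H^2(\wh G/\wh B,\C)$.
\end{thm}

Thus higher homology comes from the failure of $Y_\sigma$ to have pure cohomology, and Jordan blocks come from Chern classes. For $P\neq B$ the theorem does not count the nongeneric constituents. These never occur as quotients of $J_0^P(\pi)$, and we obtain a complete list of embeddings.

\begin{corollary}\label{embed}
Let $\sigma$ be an irreducible representation of $M(\R)$. Then $\pi$ embeds in $\Ind_P\sigma$ if and only if $\sigma$ is generic and $Y_\sigma\neq\varnothing$. In particular, every generic constituent of any $J_i^P(\pi)$ is a quotient of $J_0^P(\pi)$.
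\end{corollary}

To prove Theorem~\ref{main}, we first apply translation functors to a deformed antidominant principal series. This produces injective modules whose spaces of Whittaker functionals are equivariant cohomology rings of Bott--Samelson varieties. The main step identifies the $\pi$-isotypic part of their socles with the dual of the invariant cohomology of a general fibre. It rests on the observation that the inverse of Shahidi's local coefficient is, up to a unit, the Euler class of a closed orbit. We then resolve induced modules by these injective modules. The resulting complex is the Gysin complex of a compactification of a flag bundle over $Y_\sigma$.

The comparison through cohomology rings is Soergel's method \cite{Soe90}. The closest earlier work is that of Bezrukavnikov and Vilonen \cite{BV21}, who used it to prove Koszul duality for quasi-split groups at regular integral infinitesimal character; see also \cite{IY23}. In that setting Proposition~\ref{socle} is close to their results. Our proof does not use their theorem, and it covers singular and nonintegral infinitesimal characters. The complexes in Section~\ref{s4} are Rouquier's \cite{Rou06}, and their relation to weight filtrations is familiar from \cite{WW17}.

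As an application, we remove general position from the description of Rankin--Selberg $L$-functions by derivatives. Write $\pord$ for the order of a pole. For an irreducible generic quotient $\sigma$ of a derivative of $\pi$, put
\[
e(\pi,\sigma)=\pord_{0}L(s,\pi\times\sigma^\vee)-\pord_{0}L(s,\sigma\times\sigma^\vee).
\]
We shall see that this is the dimension of a nonempty variety, so it is nonnegative.

\begin{thm}\label{RS}
Let $\pi_1$ and $\pi_2$ be irreducible generic representations of $\GL_{n_1}(\R)$ and $\GL_{n_2}(\R)$, and let $s_0\in\C$. Then
\[
\pord_{s_0}L(s,\pi_1\times\pi_2)=\max\bigl\{\pord_{s_0}L(s,\sigma_1\times\sigma_2)+e(\pi_1,\sigma_1)+e(\pi_2,\sigma_2)\bigr\}.
\]
The maximum is over $1\leq k\leq\min(n_1,n_2)$ and the irreducible generic quotients $\sigma_i$ of $\pi_i^{(n_i-k)}$ such that $s_0$ is an exceptional pole for $(\sigma_1,\sigma_2)$. An empty maximum is zero.
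\end{thm}

In general position the terms $e(\pi_i,\sigma_i)$ vanish, and we recover the l.c.m.\ formula of \cite[Theorem~1.2]{JNY26}. Without that hypothesis the l.c.m.\ formula can fail, even when all the derivatives are semisimple (Example~\ref{counter}).

Section~\ref{s2} collects the results that we quote and defines $Y_\sigma$. Section~\ref{s3} compares translation functors with equivariant cohomology. Theorem~\ref{main} and Corollary~\ref{embed} are proved in Section~\ref{s4}, and Theorem~\ref{RS} in Section~\ref{s5}.

\section{Notation and Preliminaries}\label{s2}

\subsection{Representations}
Gothic letters denote complexified Lie algebras. Let $W$ be the absolute Weyl group, $w_0$ its longest element, and $\Gamma=\operatorname{Gal}(\C/\R)$. Fix a maximal compact subgroup $K_G$ of $G(\R)$ whose Cartan involution preserves $T$, and a generic unitary character $\psi$ of $N(\R)$. The word \emph{generic} always refers to $\psi$, or to its restriction in the case of $M$.

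Let $\mathcal C_G$ be the category of $(\mf g,K_G)$-modules that are unions of submodules of finite length. We write $\Ind_P$ for normalized induction and $I(\chi)=\Ind_B\chi$. The functors $J_i^P$ preserve finite length \cite[Proposition~2.24]{HS83}.

For $V$ of finite length, let $\Wh(V)$ be the space of continuous Whittaker functionals on its Casselman--Wallach globalization. The functor $\Wh$ is exact. The space $\Wh(I(\chi))$ is a line, spanned by the Jacquet integral, which is entire in $\chi$; see \cite{CHM00} and \cite[Chapter~15]{Wal92}. Restriction to the open Bruhat cell gives a natural isomorphism
\begin{equation}\label{hered}
\Wh(\Ind_PV)\cong\Wh(V).
\end{equation}
Indeed, this map is bijective when $V$ is a principal series, and every irreducible module is both a submodule and a quotient of principal series.

Being exact, $\Wh$ is represented by an injective object of $\mathcal C_G$. This object is $\cW=\bigoplus_\tau\cW_\tau$, where $\tau$ runs over the irreducible generic representations and $\cW_\tau$ is the injective hull of $\tau$. We put $\Wh(E)=\Hom(E,\cW)$ for all $E\in\mathcal C_G$. Note that $\dim\Hom(V,\cW_\tau)=[V:\tau]$.

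Call $E\in\mathcal C_G$ \emph{acyclic} if $\Ext^i_{\mf g,K_G}(V,E)=0$ for all $i>0$ and all $V$ of finite length. Acyclic modules are injective in $\mathcal C_G$. Acyclicity passes to direct summands and to tensor products with finite-dimensional representations. If $E\in\mathcal C_M$ is acyclic and $V$ has finite length, the spectral sequence of Frobenius reciprocity \cite[Chapters~V and~XI]{KV95} gives
\begin{equation}\label{frob}
\Ext^i_{\mf g,K_G}(V,\Ind_PE)\cong\Hom(J_i^P(V),E).
\end{equation}

Write $T(\R)=T_c\times\exp\mf a_0$ with $T_c$ compact. Let $S$ be the ring of formal power series on $\mf a^*$, with maximal ideal $\mf m_S$. It acts on $\C[\mf a_0]$ by differential operators, and $T(\R)$ acts by translations. For a character $\chi$ of $T(\R)$, put
\[
\wI(\chi)=\Ind_B(\chi\otimes\C[\mf a_0]).
\]
Every nonzero element of $S$ acts surjectively on $\wI(\chi)$, and the submodule killed by $\mf m_S$ is $I(\chi)$. The Jacquet integral identifies $\Wh(\wI(\chi))$ with $S$, so that $\mf m_S$ consists of the functionals vanishing on $I(\chi)$.

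\begin{lemma}\label{anti}
Suppose that $\lambda_0=d\chi_0$ satisfies $\operatorname{Re}\langle\lambda_0,\alpha^\vee\rangle<0$ for all positive roots $\alpha$. Then $\wI(\chi_0)$ is acyclic. The space $\Hom(I(\chi),\wI(\chi_0))$ is a line if $\chi\in W^\Gamma\chi_0$, and is zero otherwise.
\end{lemma}

\begin{proof}
The module $\chi_0\otimes\C[\mf a_0]$ is acyclic by the Poincar\'e lemma. By \eqref{frob}, $\Ext^i(V,\wI(\chi_0))$ is dual to the generalized $\chi_0$-eigenspace of $J_i^B(V)$. By the Casselman--Osborne lemma we may assume that $V$ has generalized infinitesimal character $\lambda_0$, and then all exponents are restrictions of elements of $W\lambda_0$. An exponent in positive degree exceeds some exponent in degree zero by a nonzero sum of positive restricted roots \cite[Proposition~2.32]{HS83}. This is impossible for $\lambda_0$, so $\wI(\chi_0)$ is acyclic.

By \cite[Theorem~3.6]{HS83} and the induced character formula,
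\[
\sum_i(-1)^iJ_i^B(I(\chi))=\sum_{u\in W^\Gamma}u\chi
\]
in the Grothendieck group. As $\lambda_0$ is regular, the second assertion follows.
\end{proof}

\subsection{Langlands Parameters}
Let ${}^LG=\wh G\rtimes\Gamma$, with standard subgroups $\wh P=\wh M\wh U\supset\wh B=\wh T\wh N$. A \emph{pair} $(y,\lambda)$ consists of $y\in{}^LG\setminus\wh G$ and a semisimple $\lambda\in\wh{\mf g}$ with $y^2=\exp(2\pi i\lambda)$. Every Langlands parameter gives a pair, as in the introduction. Put
\[
H=Z_{\wh G}(y^2)^\circ,\qquad K=Z_H(y).
\]
Thus $K$ is a symmetric subgroup of $H$, possibly disconnected. Two pairs are \emph{linked} if they are $\wh G$-conjugate to $(y,\lambda)$ and $(y,\Ad(h)\lambda)$ with $h\in H$.

For a finite-dimensional representation $V$ of ${}^LG$ and $a\in\C$, let $F_aV$ be the sum of the eigenspaces of $\lambda$ with eigenvalues in $a+\Z_{\leq0}$. The \emph{flat} of $\lambda$ is $\Lambda=\lambda+F_{-1}\wh{\mf g}$. Its stabilizer in $\wh G$ is the parabolic subgroup of $H$ with Lie algebra $F_0\wh{\mf g}$, and this subgroup is transitive on $\Lambda$. The classes of Langlands parameters linked to $(y,\lambda)$ correspond bijectively to the $K$-orbits on the flag variety $H\cdot\Lambda$. The component group of the stabilizer of a point is $A_\phi$. For these facts see \cite[Chapters~5--7 and~12]{ABV92}. The flats there have the opposite sign, and the substitution $(y,\lambda)\mapsto(y^{-1},-\lambda)$ exchanges the two conventions.

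For the torus $T$, conjugacy classes of pairs correspond to characters $\chi$, with $\lambda=d\chi$. Multiplication of $\chi$ by $\mu\in X^*(T)$ replaces $(y,\lambda)$ by $(y,\lambda+\mu)$.

For the pair of a Langlands parameter $\phi$, we have
\begin{equation}\label{pole}
\begin{aligned}
\pord_0L(s,\phi,V)&=\dim\{v\in F_0V\mid yv=v\},\\
\pord_1L(s,\phi,V)&=\dim\{v\in F_{-1}V\mid yv=-v\}.
\end{aligned}
\end{equation}
The second formula follows from the first by twisting, and the first can be checked on irreducible representations of $W_\R$. On $\operatorname{sgn}^\epsilon|\cdot|^a$, the factor is $\Gamma_\R(s+a+\epsilon)$ and $y=(-1)^\epsilon e^{\pi ia}$. On the representation induced from $z^a\bar z^b$ with $a-b\in\Z_{>0}$, the factor is $\Gamma_\C(s+a)$ and $y$ exchanges the two eigenlines of $\lambda$.

\begin{prop}\label{LLC}
Each linkage class contains the parameter of exactly one irreducible generic representation, and this parameter corresponds to the open $K$-orbit. The generic constituent of $I(\chi)$ is the one linked to $\chi$.
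\end{prop}

\begin{proof}
A packet has a generic member if and only if its adjoint $L$-function is regular at $s=1$ \cite[Appendix~B]{GI16}. That member is unique \cite{Kos78,Vog78,She08}. For $V=\wh{\mf g}$, the second space in \eqref{pole} is the conormal space of the $K$-orbit at $\Lambda$. This proves the first assertion. The orbit of any constituent of $I(\chi)$ contains the orbit of $\chi$ in its closure \cite[Proposition~1.11 and Corollary~1.25]{ABV92}, so the two are linked.
\end{proof}

\subsection{The Varieties $Y_\sigma$}\label{sY}
Let $(y_\phi,\lambda)$ be the pair of the generic representation $\pi$, and let $\Lambda$ be its flat. Suppose that $y_\phi$ normalizes $P'=g\wh Pg^{-1}$. Then $P'\cap H$ is parabolic in $H$, so it shares a maximal torus with the stabilizer of $\Lambda$. The Lie algebra of each such torus meets $\Lambda$ in one point. Hence $\Lambda\cap\operatorname{Lie}P'$ is nonempty, and any two of its elements are conjugate under $P'\cap H$.

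Choose such an element $\lambda'$, and project $(g^{-1}y_\phi g,\Ad(g^{-1})\lambda')$ from ${}^LP$ to ${}^LM$. We obtain a pair for $M$ whose linkage class depends only on $P'$.

\begin{defn}\label{def:Y}
For an irreducible generic representation $\sigma$ of $M(\R)$, let $Y_\sigma$ be the set of $P'\in(\wh G/\wh P)^{y_\phi}$ for which this pair is linked to $\sigma$.
\end{defn}

Choose a character of $T(\R)$, with pair $(y,\lambda_1)$, whose principal series for $M$ has $\sigma$ as a constituent. Let $\Lambda_1\subset\wh{\mf g}$ be the flat of $\lambda_1$. From now on $H$ and $K$ are the groups attached to this $y$. Put
\[
B_H=\wh B\cap H,\qquad P_H=\wh P\cap H,\qquad O=P_H\cdot\Lambda_1 .
\]

\begin{lemma}\label{fibre}
If $Y_\sigma\neq\varnothing$, then $\pi$ is linked to $(y,\lambda_1)$. If $\pi$ is linked to $(y,\lambda_1)$, conjugate $\phi$ so that $y_\phi=y$ and $\Lambda\in H\cdot\Lambda_1$. Then $Y_\sigma$ is the fibre over $\Lambda$ of
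\[
K\times^{K\cap\wh P}O\longrightarrow H\cdot\Lambda_1 .
\]
In particular, $Y_\sigma$ is smooth and locally closed.
\end{lemma}

\begin{proof}
Let $g\wh Pg^{-1}\in Y_\sigma$. The semisimple element $g^{-1}y_\phi g$ is $\wh U$-conjugate to its projection. After changing $g$ by an element of $\wh P$, we may therefore assume that it equals $y$, and that the projection of $\Ad(g^{-1})\lambda'$ is $(\wh M\cap H)$-conjugate to $\lambda_1$. The semisimple element $\Ad(g^{-1})\lambda'$ of $\operatorname{Lie}P_H$ is $P_H$-conjugate to its projection. Thus $g^{-1}\Lambda\in O$, which proves the first assertion.

With $\phi$ normalized as stated, $g$ centralizes $y$. It lies in $H$ because the stabilizer of $\Lambda$ does. Hence $Y_\sigma\subset\{k\wh Pk^{-1}\mid k\in K,\ k^{-1}\Lambda\in O\}$, and the reverse inclusion is clear. The fibre is smooth because $K\cdot\Lambda$ is open.
\end{proof}

\begin{example}
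For a discrete series of $\GL_2(\R)$, the element $y$ has two fixed points on $\mathbb P^1$. They give its two embeddings into principal series. For a generic representation of $\GL_2(\C)$ with regular integral infinitesimal character, the fixed locus is $\mathbb P^1$, divided into two points and a copy of $\C^\times$. So $\dim J_0^B(\pi)=3$ and $\dim J_1^B(\pi)=1$. The exponent attached to $\C^\times$ cancels in the character of $\pi$.
\end{example}

\section{Translation Functors and Equivariant Cohomology}\label{s3}

In this section the derived group of $G$ is simply connected. We keep the pair $(y,\lambda_1)$ and put $\Xi=\lambda_1+X^*(T)$. The roots of $H$ are the coroots that are integral on $\Xi$. Let $W_H$ be their Weyl group; chambers and antidominance refer to this root system. For $\nu\in\Xi$, let $W_\nu$ be its stabilizer, $\chi_\nu$ the character with pair $(y,\nu)$, and $\pi_\nu$ the generic constituent of $I(\chi_\nu)$. By Proposition~\ref{LLC}, $\pi_{w\nu}=\pi_\nu$ for $w\in W_H$.

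Fix $\lambda_0\in\Xi$ as in Lemma~\ref{anti}, and put $\chi_0=\chi_{\lambda_0}$. Every coroot is indivisible in $X_*(T)$. So for each simple reflection $s$ of $W_H$ we can choose an antidominant $\lambda_s\in\Xi$ with $W_{\lambda_s}=\{1,s\}$.

\subsection{Translation Functors}
Write $\tr_{\nu\to\nu'}$ for the translation functor between modules of generalized infinitesimal characters $\nu$ and $\nu'$, and $\tr^M_{\nu\to\nu'}$ for its analogue for $M$. For antidominant $\nu\in\Xi$, put
\[
\Psi_\nu=\tr_{\lambda_0\to\nu},\qquad\Phi_\nu=\tr_{\nu\to\lambda_0},\qquad\theta_s=\Phi_{\lambda_s}\Psi_{\lambda_s}.
\]
Let $R$ be the ring of formal power series on $\mf t^*$. By centring at $\nu$, we identify the completion of $Z(\mf g)$ at $\nu$ with $R^\nu=R^{W_\nu}$. The functors $\Psi_\nu$ and $\Phi_\nu$ are exact, $R^\nu$-linear, and adjoint on both sides \cite{BG80,BG99}. Let $\varepsilon:\theta_s\to\mathrm{id}$ be the counit.

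The next two lemmas are standard; compare \cite{SV80} and \cite{Bac97}.

\begin{lemma}\label{trind}
Let $\nu\in\Xi$ be regular, and let $\nu'\in\Xi$ lie in the closure of its chamber. Let $V,V'\in\mathcal C_M$ have generalized infinitesimal characters $\nu,\nu'$. Then, naturally in $V$,
\[
\tr_{\nu\to\nu'}\Ind_PV\cong\Ind_P\tr^M_{\nu\to\nu'}V .
\]
The module $\tr_{\nu'\to\nu}\Ind_PV'$ has a natural increasing filtration with quotients
\[
\Ind_P\tr^M_{\nu'\to w\nu}V',\qquad w\in(W_{\nu'}\cap W_M)\backslash W_{\nu'} .
\]
If $w'\nu-w\nu$ is a positive multiple of a root in $\mf u$, the term for $w'$ precedes the term for $w$.
\end{lemma}

\begin{proof}
For a finite-dimensional representation $F$ of $G$, we have $F\otimes\Ind_PV=\Ind_P(F|_P\otimes V)$. Filter $F|_P$ by the weights of a central cocharacter of $M$ that is positive on $\mf u$; larger weights come first. After projection to an infinitesimal character of $G$, the graded pieces are induced from projective functors for $M$. These are determined by their effect on characters of Verma modules \cite{BG80}. The usual formulas for translating Verma modules now give both assertions.
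\end{proof}

For modules over $R$ and $R^\nu$, we also write $\Psi_\nu$ for restriction of scalars and $\Phi_\nu$ for $R\otimes_{R^\nu}-$.

\begin{lemma}\label{trWh}
The functor $\Wh$ commutes with $\Psi_\nu$ and $\Phi_\nu$. Both adjunctions between the translation functors induce adjunctions between the corresponding functors on finitely generated modules. The identifications can be chosen so that $\varepsilon$ induces
\begin{equation}\label{gysin}
m\longmapsto\alpha_s^\vee\otimes m+1\otimes\alpha_s^\vee m .
\end{equation}
\end{lemma}

\begin{proof}
For $V$ of finite length, let $\mathbf W(V)$ be the $\mf g$-module of generalized Whittaker vectors in the continuous dual of its globalization. Then $\mathbf W(V\otimes F)=\mathbf W(V)\otimes F^*$. By Kostant \cite[\S4]{Kos78}, taking Whittaker vectors is an equivalence from the category of such generalized Whittaker modules to the category of $Z(\mf g)$-modules. Hence translation functors, and the natural transformations between them, act on $Z(\mf g)$-modules of finite length, compatibly with $\Wh$. We pass to finitely generated modules by inverse limits.

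Under this equivalence, tensoring with $F$ is given by a bimodule that is finite and free over $Z(\mf g)$. It takes the character $\eta\in\mf t^*/W$ to a module with composition factors $\eta+\mu$, where $\mu$ runs over the weights of $F$ \cite[Theorem~4.6]{Kos78}. The summand defining $\Psi_\nu$ thus has rank one, and takes $\lambda_0+\xi$ to $\nu+\xi$ for small $\xi$. So $\Psi_\nu$ acts by restriction of scalars. The remaining claims follow from the uniqueness of adjoints, since $R$ is a Frobenius extension of $R^\nu$, and \eqref{gysin} is a unit of adjunction when $\nu=\lambda_s$.
\end{proof}

The proof also gives $\dim\Wh(V\otimes F)=\dim F\cdot\dim\Wh(V)$. If $\cW[\nu]$ is the part of $\cW$ with generalized infinitesimal character $\nu$, adjunction gives
\begin{equation}\label{trW}
\Psi_\nu\cW[\lambda_0]\cong\cW[\nu]^{\oplus|W_\nu|},\qquad\Phi_\nu\cW[\nu]\cong\cW[\lambda_0].
\end{equation}

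\subsection{Modules and Varieties Attached to Words}
A \emph{word} $\Theta$ is a composable sequence of the functors $\Psi_\nu$ and $\Phi_\nu$ that starts at $\lambda_0$. We write $1$ for the empty word. Regard $S$ as a quotient of $R$ by restriction to $\mf a^*=(\mf t^*)^\Gamma$, and put
\[
E_\Theta=\Theta\wI(\chi_0),\qquad S_\Theta=\Theta S=\Wh(E_\Theta).
\]
The module $E_\Theta$ is acyclic. If $\Theta$ ends at $\nu$, Lemma~\ref{trind} gives a finite $S$-stable filtration of $E_\Theta$ with quotients of the form $\wI(\chi_{w\nu})$, $w\in W_H$. Hence $\pi_\nu$ is its only generic constituent.

An element $r\in R$ acts on $\wI(\chi_{w\lambda_0})$ as $(wr)|_{\mf a^*}\in S$. Since $G$ is quasi-split, no coroot vanishes on $\mf a^*$. These homomorphisms $R\to S$ are therefore pairwise distinct. The module $S_\Theta$ is a ring, generated by $S$ and by one copy of $R$ for each $\Phi_\nu$ in $\Theta$. Multiplication by each generator is induced by an endomorphism of $E_\Theta$.

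On the dual side, let $X_\nu$ be the $H$-orbit of the flat of an antidominant $\nu$. Put $X=X_{\lambda_0}=H/B_H$; it projects onto each $X_\nu$. Since $y$ normalizes $B_H$, the orbit $Q=K/(K\cap\wh B)$ is closed in $X$. For a $K$-variety $Z$ over $X$, let $\Psi_\nu Z$ be $Z$ viewed over $X_\nu$. For $Z$ over $X_\nu$, let $\Phi_\nu Z=Z\times_{X_\nu}X$. We obtain smooth projective $K$-varieties
\[
f_\Theta:Z_\Theta=\Theta Q\longrightarrow X_\nu .
\]

Let $H_K$ denote equivariant cohomology with complex coefficients, completed with respect to the degree. Then $H_H(X_\nu)=R^\nu$ and $H_K(Q)=S$. By the Leray--Hirsch theorem, $H_K$ commutes with $\Psi_\nu$ and $\Phi_\nu$. Thus
\[
H_K(Z_\Theta)=S_\Theta=\Wh(E_\Theta).
\]
Up to a nonzero constant, \eqref{gysin} is the Gysin map of the diagonal section $Z\to\theta_sZ$.

\begin{lemma}\label{invcyc}
Let $Z$ be a smooth projective $K$-variety over $X_\nu$, and let $F$ be its fibre over a point $\Lambda$ of the open orbit. Put $A=\pi_0(K_\Lambda)$. Then $F$ is smooth, and $H_K(Z)\to H^*(F)^A$ is surjective.
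\end{lemma}

\begin{proof}
Smoothness follows from equivariance. Let $\mathcal U$ be an open subset of a representation of $K$ on which $K$ acts freely, with quasi-projective quotient and with complement of large codimension. The smooth variety $Z\times^K\mathcal U$ computes $H_K(Z)$ in low degrees. It contains $F\times^{K_\Lambda}\mathcal U$ as an open subset. The latter is smooth and projective over $\mathcal U/K_\Lambda$, whose fundamental group is $A$. Now apply the global invariant cycle theorem \cite[Th\'eor\`eme~4.1.1]{Del71}.
\end{proof}

\subsection{Comparison of the Two Sides}
For words $\Theta,\Theta'$ ending at $\nu$, we define two subspaces of $\Hom_{R^\nu}(S_\Theta,S_{\Theta'})$. The first, $\cJ^{\rm rep}(\Theta,\Theta')$, is spanned by the maps $\Wh(u)$, where $u:E_{\Theta'}\to E_\Theta$ factors through $\cW$. The second, $\cJ^{\rm geo}(\Theta,\Theta')$, is spanned by the maps
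\[
m\longmapsto b\cdot f_{\Theta'}^*f_{\Theta*}(am),\qquad a\in S_\Theta,\ b\in S_{\Theta'} .
\]

\begin{prop}\label{ideal}
We have $\cJ^{\rm rep}(\Theta,\Theta')=\cJ^{\rm geo}(\Theta,\Theta')$.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to $\Theta=1$.} We claim that both families are stable under $\Psi_\nu$ and $\Phi_\nu$, and under composition with the adjunction maps of Lemma~\ref{trWh}. For $\cJ^{\rm rep}$ this follows from \eqref{trW}.

For $\cJ^{\rm geo}$, consider finitely generated $R^\nu$-modules with a commuting action of $H_{K^\circ}(\mathrm{pt})\rtimes\pi_0(K)$. Examples are $H_{K^\circ}(Z_\Theta)$ and
\[
C_\nu=H_{K^\circ}(X_\nu)=H_{K^\circ}(\mathrm{pt})\otimes_{R^{W_H}}R^\nu .
\]
By equivariant Poincar\'e duality on $Z_\Theta$ and $X_\nu$, the morphisms $H_{K^\circ}(Z_\Theta)\to C_\nu$ are the maps $m\mapsto f_{\Theta*}(am)$ with $a\in S_\Theta$. So $\cJ^{\rm geo}$ consists of the maps induced on $\pi_0(K)$-invariants by the morphisms that factor through a finite sum of copies of $C_\nu$. The functors $\Psi_\nu$ and $\Phi_\nu$ preserve such sums. The adjunction maps are morphisms in this category, by naturality. This proves the claim.

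Let $\Theta^*$ be the adjoint sequence of functors. By the claim, a map $S_\Theta\to S_{\Theta'}$ lies in either family if and only if its adjoint $S\to S_{\Theta^*\Theta'}$ does. We may thus assume that $\Theta=1$ and that $\Theta'$ ends at $\lambda_0$.

An $R$-linear map on $S$ is determined by its value at $1$. Let $\iota:E_1\to\cW$ be the Jacquet integral, which corresponds to $1\in S$. For $q:\cW\to E_1$, the endomorphism $z_q=\iota q$ of $\cW$ acts on the functor $\Wh$. The values at $1$ of $\cJ^{\rm rep}(1,\Theta')$ form the space $\sum_qz_qS_{\Theta'}$. It is therefore enough to prove the following statement.
\begin{equation}\label{goal}
\text{On $S_{\Theta'}$, the $z_q$ are exactly the multiplications by $f_{\Theta'}^*f_{1*}(a)$, $a\in S$.}
\end{equation}

\smallskip
\emph{Step 2: the action of $z_q$ on principal series.} On $\Wh(E_1)=S$, the operator $z_q$ is multiplication by some $c_q\in S$. Choose $r\in R$ restricting to $c_q$.

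Let $u\in W^\Gamma$. After clearing denominators, the standard intertwining operator gives a map $E_1\to\wI(u\chi_0)$. It induces an injection on $\Wh$, because the local coefficient is a nonzero meromorphic function. Hence $z_q$ acts as $r$ on $\Wh(\wI(u\chi_0))$. If $\chi\notin W^\Gamma\chi_0$, then $\Hom(\wI(\chi),E_1)=0$ by Lemma~\ref{anti}, so $z_q$ is zero on $\Wh(\wI(\chi))$.

Let $W_K\subset W_H$ be the image of $N_K(\wh T)$. Since $\lambda_0$ is regular, the character $(y,w\lambda_0)$, with $w\in W_H$, lies in $W^\Gamma\chi_0$ exactly when $w$ has a representative centralizing $y$. Thus $z_q$ acts on $\Wh(\wI(\chi_{w\lambda_0}))=S$ by
\begin{equation}\label{zw}
w(c_q)\quad\text{if }w\in W_K,\qquad\qquad0\quad\text{if }w\notin W_K .
\end{equation}

\smallskip
\emph{Step 3: the possible values of $c_q$.} Let $\mathbf e\in S$ be the equivariant Euler class of the normal bundle of $Q$ in $X$. We show that the $c_q$ form the ideal $\mathbf eS$.

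Put $E^+=\wI(w_0\chi_0)$, and let $S$ act on it as a quotient of $R$. Let $\iota^+:E^+\to\cW$ be the Jacquet integral, and $\mathcal A:E^+\to E_1$ the long intertwining operator. Both are given by absolutely convergent integrals, and $\mathcal A$ is nonzero on $I(w_0\chi_0)$. Since $E_1$ is injective, Lemma~\ref{anti} and Nakayama's lemma give $\Hom(E^+,E_1)=S\mathcal A$.

Next, $\ker\iota^+\subset\ker\mathcal A$. Indeed, $\ker\iota^+$ is stable under $R$, hence under $S$. For $h\in\ker\iota^+$, the vector-valued integral $\int h(\dot w_0ng)\psi^{-1}(n)\,dn$ therefore vanishes for all $g$. Replacing $g$ by $tg$ with $t\in T(\R)$ gives
\[
\int_{N(\R)}h(\dot w_0ng)\,\psi^{-1}(tnt^{-1})\,dn=0 .
\]
Let $t$ contract $N(\R)$. By dominated convergence, $\mathcal Ah=0$. Since $E_1$ is injective, $\mathcal A$ factors through $\iota^+$. So the maps $q\iota^+$ are exactly the maps $a\mathcal A$ with $a\in S$.

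Write $\iota\mathcal A=\gamma\iota^+$ with $\gamma\in S$. If $q\iota^+=a\mathcal A$, then Step~2 gives $c_q\iota^+=z_q\iota^+=a\gamma\iota^+$. Thus the $c_q$ form the ideal $\gamma S$. Now $\gamma$ is the inverse of the local coefficient. By \cite[Theorem~3.1]{Sha85}, it is a unit times the germ at $\xi=0$ of
\[
L(0,\chi_0e^\xi,\wh{\mf n}^*)\big/L(1,\chi_0e^\xi,\wh{\mf n}),\qquad\xi\in\mf a^* .
\]
By the choice of $\lambda_0$, the numerator is a unit and $F_{-1}\wh{\mf n}=\wh{\mf n}\cap\mf h$. Apply \eqref{pole} to each $\mf a^*$-weight space of $\wh{\mf n}$. It shows that $\gamma$ is a unit times the product of the weights of $\mf a^*$ on the $(-1)$-eigenspace of $y$ in $\wh{\mf n}\cap\mf h$. This eigenspace is the conormal space of $Q$ at the base point. Hence $\gamma S=\mathbf eS$.

\smallskip
\emph{Step 4: localization.} By naturality, $z_q$ commutes with the generators of the ring $S_{\Theta'}$. So it is multiplication by an element $\zeta\in S_{\Theta'}$.

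Let $D\subset K\cap\wh T$ be the torus with Lie algebra $\mf a^*$. The ring $S_{\Theta'}$ is the $D$-equivariant cohomology of the fibre of the first projection $Z_{\Theta'}\to Q$. It is free over $S$, so it embeds in a product of copies of $S$ indexed by the finitely many $D$-fixed points of that fibre. At a fixed point lying over $wB_H\in X$, the ring $R$ acts by $r\mapsto(wr)|_{\mf a^*}$. These characters are distinct. Comparison with the filtration of $E_{\Theta'}$, over the fraction field of $S$, shows that the value of $\zeta$ at this point is \eqref{zw}.

On the other hand, $wB_H\in Q$ if and only if $w\in W_K$. The restriction of $f_{1*}(a)$ to $wB_H$ is $w(a\mathbf e)$ in that case, and zero otherwise. Therefore $\zeta=f_{\Theta'}^*f_{1*}(c_q/\mathbf e)$. Together with Step~3, this proves \eqref{goal}.
\end{proof}

Let $\Theta$ end at $\nu$, and let $F_\Theta$ be the fibre of $f_\Theta$ over a point of the open orbit. Composition of maps pairs $\Wh(E_\Theta)$ and $\Hom(\pi_\nu,E_\Theta)$ into the line $\Wh(\pi_\nu)$. By the exactness of $\Wh$ and Lemma~\ref{invcyc}, we have two surjections
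\begin{equation}\label{two}
S_\Theta\longrightarrow\Hom(\pi_\nu,E_\Theta)^*,\qquad S_\Theta\longrightarrow H^*(F_\Theta)^A .
\end{equation}

\begin{prop}\label{socle}
The two maps \eqref{two} have the same kernel.
\end{prop}

\begin{proof}
For the word $\Psi_\nu$ we have $E_{\Psi_\nu}=\wI(\chi_\nu)$ and $S_{\Psi_\nu}=S$. We show that each kernel equals
\[
\{m\in S_\Theta\mid u(m)\in\mf m_S\text{ for all }u\in\cJ(\Theta,\Psi_\nu)\},
\]
where $\cJ$ is the family of Proposition~\ref{ideal}.

On the first side, the maps $u$ are spanned by $m\mapsto mq\ell$, with $\ell:\wI(\chi_\nu)\to\cW_{\pi_\nu}$ and $q:\cW_{\pi_\nu}\to E_\Theta$. Suppose that $m$ is in the first kernel. Then $mq$ kills the socle of $\cW_{\pi_\nu}$. Since $I(\chi_\nu)$ has just one generic constituent, $mq\ell(I(\chi_\nu))$ is a submodule of $\cW$ without generic constituents. It is therefore zero, which means that $mq\ell\in\mf m_S$.

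Conversely, suppose that $mj\neq0$ for some $j:\pi_\nu\to E_\Theta$. Extend $j$ to $q:\cW_{\pi_\nu}\to E_\Theta$. Then $mq$ is injective, so $mq\ell\notin\mf m_S$ when $\ell$ is the Jacquet integral.

On the second side, the constant term of $b\cdot f_{\Psi_\nu}^*f_{\Theta*}(am)$ is $b(0)\int_{F_\Theta}am$. The Poincar\'e pairing is nondegenerate on $H^*(F_\Theta)^A$. By Lemma~\ref{invcyc}, these integrals vanish for all $a$ exactly when $m$ restricts to zero on $F_\Theta$.
\end{proof}

\section{Proof of the Main Theorem}\label{s4}

We may assume that the derived group of $G$ is simply connected. To see this, choose a $z$-extension $G'\to G$, whose kernel $Z$ is an induced central torus. It is surjective on real points, and pulling back does not change $\mf u$-homology. The flag varieties of $\wh G\subset\wh G{}'$ coincide. By Proposition~\ref{LLC}, distinct linkage classes for $M$ remain distinct, so the $Y_\sigma$ are unchanged. Finally, $\wh Z^\Gamma$ is connected, so the centralizer of $\phi$ changes only by central elements.

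Fix $\sigma$ and $(y,\lambda_1)$ as in Section~\ref{sY}, and put $W_P=W_H\cap W_M$. Replacing $\lambda_1$ by a $W_P$-conjugate, we assume that it is antidominant for $M$. Section~\ref{s3} applies to both $G$ and $M$, with the same $\lambda_0$ and $\lambda_s$. A superscript $M$ refers to the latter. Let $\sigma_0$ be the generic representation of $M(\R)$ linked to $\chi_0$, and put
\[
E^P=\Ind_P\cW_{\sigma_0},\qquad Z^P=K\times^{K\cap\wh P}(P_H/B_H).
\]
We regard $Z^P$ as a variety over $X$. Let $\Upsilon$ be the product of the $\theta_s$ along a reduced expression of the longest element of $W_P$. The map $f_\Upsilon$ factors through a surjection $g:Z_\Upsilon\to Z^P$.

\begin{lemma}\label{summand}
\leavevmode
\begin{enumerate}
\item The module $\cW_{\sigma_0}$ is a direct summand of $E_\Upsilon^M$.
\item The module $E^P$ is a direct summand of $E_\Upsilon$, in such a way that $\Wh(E^P)\subset S_\Upsilon$ is $g^*H_K(Z^P)$. The map $g^*$ is injective.
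\item We have $\tr^M_{\lambda_0\to\lambda_1}\cW_{\sigma_0}\cong\cW_\sigma^{\oplus d}$, where $d=|W_{\lambda_1}\cap W_M|$. The module $\cW_\sigma$ is acyclic, and $\sigma$ is its only generic constituent.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The map $f=f^M_\Upsilon:Z^M_\Upsilon\to X^M$ is surjective. By Lemma~\ref{invcyc}, there is a homogeneous class $a$ with $f_*(a)=1$. Then $f^*$ is injective, and $m\mapsto f^*f_*(am)$ is a projection onto its image. By Proposition~\ref{ideal}, this projection is $\Wh(p)$ for an endomorphism $p$ of $E^M_\Upsilon$ that factors through a finite sum of copies of $\cW_{\sigma_0}$.

The submodules of $E^M_\Upsilon$ killed by powers of the maximal ideal of $R$ have finite length, are stable under $p$, and exhaust $E^M_\Upsilon$. Fitting's lemma gives $E^M_\Upsilon=E'\oplus E''$, with $p$ invertible on $E'$ and locally nilpotent on $E''$. Hence $\Wh(E')$ is the image of $f^*$, and $E'$ is a sum of copies of $\cW_{\sigma_0}$. By Proposition~\ref{socle}, the number of copies is the dimension of the image of $\Wh(E')$ in the cohomology of a general fibre of $f$. This dimension is one.

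(2) Lemma~\ref{trind} gives $\Ind_PE^M_\Upsilon\cong E_\Upsilon$. By \eqref{hered}, this induces a bijection of $S_\Upsilon$ with itself. It commutes with $S$ and with all the copies of $R$, so it is multiplication by a unit. We may assume that this unit is $1$, after composing with an automorphism of $E_\Upsilon$. Finally, $g$ is obtained from $f$ by applying $K\times^{K\cap\wh P}-$, so $g^*$ is identified with $f^*$.

(3) By (1), the module $\Psi^M_{\lambda_1}\cW_{\sigma_0}$ is acyclic and has no generic constituent other than $\sigma$. By \eqref{trW}, it is a sum of copies of $\cW_\sigma$. Their number is
\[
\dim\Hom(\Phi^M_{\lambda_1}\sigma,\cW_{\sigma_0})=\dim\Wh(\Phi^M_{\lambda_1}\sigma)=d .
\]
Here we used that $\Phi^M_{\lambda_1}\sigma$ is a subquotient of a module $E^M_\Theta$, so that all its generic constituents are $\sigma_0$.
\end{proof}

Let $\kappa$ be the antidominant element of $W_H\lambda_1$, and let $x\in W_H$ be the shortest element with $x\kappa=\lambda_1$. Since $\lambda_1$ is antidominant for $M$, the element $x$ is shortest in $W_PxW_\kappa$. Choose a reduced expression $x=s_1\cdots s_l$. Each $x_j=s_1\cdots s_j$ is then shortest in $W_Px_j$. For $V\in\mathcal C_M$ of generalized infinitesimal character $\lambda_0$, put
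\[
D_j(V)=\Ind_P\tr^M_{\lambda_0\to x_j\lambda_0}V .
\]

\begin{lemma}\label{ses}
For $V=\cW_{\sigma_0}$ and $1\leq j\leq l$, there is an exact sequence
\[
0\longrightarrow D_j(V)\longrightarrow\theta_{s_j}D_{j-1}(V)\overset{\varepsilon}{\longrightarrow}D_{j-1}(V)\longrightarrow0,
\]
compatible with the endomorphisms of $V$.
\end{lemma}

\begin{proof}
The root $\beta=x_{j-1}\alpha_{s_j}$ lies in $\mf u$, and $x_j\lambda_0-x_{j-1}\lambda_0$ is a positive multiple of $\beta$. Lemma~\ref{trind} therefore gives such an exact sequence for every $V$, naturally in $V$, with some surjection in place of $\varepsilon$. By adjunction this surjection factors through $\varepsilon$, so $\varepsilon$ is surjective.

Let $c:D_j(V)\to D_{j-1}(V)$ be the restriction of $\varepsilon$. By naturality, $c$ commutes with the action of $\beta^\vee\in R$ through $V$. It also commutes with the action of $\alpha_{s_j}^\vee\in R$ through $Z(\mf g)$. The latter equals $-\beta^\vee$ on the source and $\beta^\vee$ on the target. Hence $c\circ\beta^\vee=0$.

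By Lemma~\ref{summand}(1), $\cW_{\sigma_0}$ is a summand of a successive extension of modules $\wI^M(\chi_{w\lambda_0})$. On each of these, $\beta^\vee$ acts by a nonzero element of $S$, and so surjectively. Thus $c=0$ for $\cW_{\sigma_0}$ and for all its submodules. For a submodule $V$ of finite length, comparison of lengths now gives $\ker\varepsilon=D_j(V)$. The lemma follows on taking the union.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $L\subset\{1,\dots,l\}$, let $\Theta_L$ be obtained from $\Psi_\kappa\theta_{s_l}\cdots\theta_{s_1}$ by omitting the factors $\theta_{s_j}$ with $j\in L$. The maps $\varepsilon$ define a commutative cube, with total complex
\[
\mathcal K^i=\bigoplus_{|L|=i}\Theta_LE^P .
\]
By Lemma~\ref{ses} and induction on $l$, this complex is a resolution of $\Psi_\kappa D_l(\cW_{\sigma_0})$. By Lemmas~\ref{trind} and~\ref{summand}, that module is $(\Ind_P\cW_\sigma)^{\oplus d}$, and the terms $\mathcal K^i$ are acyclic. Now \eqref{frob} gives
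\begin{equation}\label{hom}
H^i\bigl(\Hom(\pi,\mathcal K^\bullet)\bigr)\cong\Hom(J_i^P(\pi),\cW_\sigma)^{\oplus d}.
\end{equation}
This space has dimension $d\,[J_i^P(\pi):\sigma]$.

If $\pi\neq\pi_\kappa$, then $\Hom(\pi,\mathcal K^\bullet)=0$, and $Y_\sigma$ is empty by Lemma~\ref{fibre}. So assume that $\pi=\pi_\kappa$, and normalize $\phi$ as in that lemma. Then $\Lambda$ lies in the open $K$-orbit of $X_\kappa$. Let $F_L$ be the fibre of $\Theta_LZ^P$ over $\Lambda$.

By Lemma~\ref{summand}(2), we have $\Wh(\Theta_LE^P)=H_K(\Theta_LZ^P)$ inside $S_{\Theta_L\Upsilon}$. Consider the images of this subspace under the two maps \eqref{two}. The first is $\Hom(\pi,\Theta_LE^P)^*$, since $\Theta_LE^P$ is a direct summand. The map $F_{\Theta_L\Upsilon}\to F_L$ is a surjection of smooth projective varieties, so it is injective on cohomology. By Lemma~\ref{invcyc}, the second image is therefore $H^*(F_L)^{A_\phi}$. Proposition~\ref{socle} gives
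\[
\Hom(\pi,\Theta_LE^P)^*=H^*(F_L)^{A_\phi}
\]
as quotients of $H_K(\Theta_LZ^P)$. By \eqref{gysin}, the maps $\varepsilon$ induce the Gysin maps of the inclusions $F_{L\cup\{j\}}\subset F_L$, up to nonzero constants depending only on $j$. Here Gysin maps commute with restriction to the fibres, because all the varieties are smooth over the open orbit.

A point of $\Theta_\varnothing Z^P$ consists of a point of $Z^P$, with image $b_0\in X$, and points $b_1,\dots,b_l\in X$ such that $b_{j-1}$ and $b_j$ have the same image in $X_{\lambda_{s_j}}$. The subvariety $\Theta_LZ^P$ is given by $b_{j-1}=b_j$ for $j\in L$. So the $F_{\{j\}}$ are smooth divisors with normal crossings in $F_\varnothing$, and their intersections are the $F_L$. Let $\widetilde Y$ be the complement of these divisors.

The Gysin complex $\bigoplus_LH^*(F_L)$ is the first page of the weight spectral sequence of $\widetilde Y$. This spectral sequence degenerates at the second page \cite[\S3.2]{Del71}. The classes in $H^{k-i}(F_L)$ with $|L|=i$ contribute to $\gr^W_{k+i}H^k(\widetilde Y)$. Hence the dual of \eqref{hom} is
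\begin{equation}\label{wt}
\bigoplus_k\gr^W_{k+i}H^k(\widetilde Y)^{A_\phi}.
\end{equation}

Since $x$ is shortest in $W_Px$, the variety $\widetilde Y$ is the fibre over $\Lambda$ of $K\times^{K\cap\wh P}(P_HxB_H/B_H)$. Since $x$ is shortest in $W_PxW_\kappa$, the map $P_HxB_H/B_H\to O$ is a fibration whose fibre is the flag variety with Weyl group
\[
W_P\cap xW_\kappa x^{-1}=W_{\lambda_1}\cap W_M .
\]
By Lemma~\ref{fibre}, $\widetilde Y\to Y_\sigma$ is a fibration with the same fibre. The cohomology of that fibre has dimension $d$ and is generated by Chern classes from $X$. By the Leray--Hirsch theorem, $H^*(\widetilde Y)$ is a sum of $d$ copies of $H^*(Y_\sigma)$, compatibly with $A_\phi$. In each copy, degree and weight are shifted by the same amount. Dividing the dimension of \eqref{wt} by $d$ gives the first assertion.

If $P=B$ and $\sigma=\chi$, then $d=1$, $Z^P=Q$ and $\widetilde Y=Y_\chi$. The dual of \eqref{hom} is the generalized $\chi$-eigenspace of $J_i^B(\pi)$. On it, $\xi\in\mf a\subset S$ acts as $\xi-d\chi(\xi)$. All our identifications are $S$-linear, and $S=H_K(Q)$ acts on \eqref{wt} by Chern classes restricted from $Q\subset\wh G/\wh B$. This gives the second assertion.
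\end{proof}

\begin{proof}[Proof of Corollary~\ref{embed}]
If $\pi\subset\Ind_P\sigma$, then $\sigma$ is generic by \eqref{hered}. It is a quotient of $J_0^P(\pi)$, so $Y_\sigma\neq\varnothing$.

Conversely, suppose that $Y_\sigma\neq\varnothing$. The class $1\in H^0(Y_\sigma)$ shows that $[J_0^P(\pi):\sigma]>0$. Hence $\pi$ embeds in $\Ind_P\cW_\sigma$, and so in $\Ind_P\tau$ for some constituent $\tau$ of $\cW_\sigma$. This $\tau$ is generic, and Lemma~\ref{summand}(3) gives $\tau=\sigma$. The last assertion of the corollary now follows from Theorem~\ref{main}.
\end{proof}

\section{Archimedean Derivatives and Exceptional Poles}\label{s5}

Let $G_n=\GL_n(\R)$. For this group, $y$ and $\Lambda$ amount to a \emph{filtered space}. By this we mean a vector space $V$ with a semisimple automorphism $y$, and an increasing filtration $F_aV$ of each eigenspace of $y^2$, indexed by the $a$ for which $e^{2\pi ia}$ is the eigenvalue. Duals, tensor products, and $y$-stable subspaces and quotients inherit this structure.

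The \emph{type} of $V$ consists of the multiplicities of the eigenvalues of $y$ and the numbers $\dim F_aV$. Types are the same as linkage classes. We call $V$ \emph{generic} if it is isomorphic to the filtered space $V_\pi$ of an irreducible generic representation $\pi$. By Proposition~\ref{LLC}, this is a nonempty open condition on the filtrations of a given type. Put
\[
\cT(V_1,V_2)=\{t\in F_0(V_1\otimes V_2)\mid yt=t\}.
\]
This is the space of morphisms $V_2^\vee\to V_1$. By \eqref{pole},
\begin{equation}\label{RSpole}
\pord_0L(s,\pi_1\times\pi_2)=\dim\cT(V_{\pi_1},V_{\pi_2}).
\end{equation}

Let $P\subset G_n$ have Levi subgroup $G_k\times G_{n-k}$. The derivative $\pi^{(n-k)}$ is the Hausdorff Whittaker quotient, in the second variable, of the globalization of $J_0^P(\pi)$; see \cite{Cha15} and \cite[Section~5]{JNY26}.

\begin{prop}\label{deriv}
Let $\pi$ and $\sigma$ be irreducible generic representations of $G_n$ and $G_k$. Then $\sigma$ is a quotient of $\pi^{(n-k)}$ if and only if $V_\pi$ has a $y$-stable subspace isomorphic to $V_\sigma$. In this case, such subspaces form a variety of dimension $e(\pi,\sigma)$.
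\end{prop}

\begin{proof}
The $y$-stable subspaces of $V_\pi$ with the type of $\sigma$ form the variety $Y_{\sigma\boxtimes\sigma'}$, where $\sigma'$ is the generic representation of the complementary type, if there is one.

If $\sigma$ is a quotient of $\pi^{(n-k)}$, the quotient map induces a nonzero map on some irreducible subquotient of $J_0^P(\pi)$. That subquotient is $\sigma\boxtimes\sigma'$ with $\sigma'$ generic, so $Y_{\sigma\boxtimes\sigma'}\neq\varnothing$ by Theorem~\ref{main}. Conversely, if this variety is nonempty, then $\sigma$ is a quotient of $\pi^{(n-k)}$ by Corollary~\ref{embed}.

Now fix $V'\in Y_{\sigma\boxtimes\sigma'}$. Vary the filtration of $V_\pi$, keeping the types of $V_\pi$ and $V'$ fixed. These filtrations form the irreducible variety $O$ of Section~\ref{sY}. The genericity of the whole space and the genericity of $V'$ are nonempty open conditions on $O$, so they can be satisfied together. Hence $V_\pi$ has a subspace isomorphic to $V_\sigma$.

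The morphisms $V_\sigma\to V_\pi$ that are injective on associated graded spaces thus form a nonempty open subset of $\Hom(V_\sigma,V_\pi)$. Our variety is its quotient by the free action of $\operatorname{Aut}(V_\sigma)$. The dimension follows from \eqref{RSpole}.
\end{proof}

Let $\sigma_1,\sigma_2$ be irreducible generic representations of $G_k$. Recall that $s_0$ is an \emph{exceptional pole} for $(\sigma_1,\sigma_2)$ if, for some $m\geq0$,
\[
\Hom_{G_k}\bigl(\sigma_1\mathbin{\wh\otimes}\sigma_2\otimes\Sym^m\C^k,|\det|^{-s_0}\bigr)\neq0 .
\]
By \cite[Theorem~1.1]{JNY26}, this agrees with the definition by Rankin--Selberg integrals.

\begin{lemma}\label{exc}
The point $0$ is an exceptional pole for $(\sigma_1,\sigma_2)$ if and only if $\cT(V_{\sigma_1},V_{\sigma_2})$ contains a nondegenerate tensor.
\end{lemma}

\begin{proof}
The first condition says that $\sigma_2^\vee$ is a quotient of $\sigma_1\otimes F$, with $F=\Sym^m\C^k$ for some $m$. Every irreducible quotient $\tau'$ of $\sigma_1\otimes F$ is generic, because $\sigma_1\subset\tau'\otimes F^*$. If $\tau$ is a generic constituent of $\sigma_1\otimes F$, there is a nonzero map $\sigma_1\otimes F\to\cW_\tau$. An irreducible quotient of its image is generic, and so equals $\tau$ by Lemma~\ref{summand}(3). Thus every generic constituent is a quotient.

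Let $\sigma_1$ be a constituent of $I(\chi)$, where $\chi$ has pair $(y,\lambda)$. The generic constituents of $\sigma_1\otimes F$ are those of $I(\chi)\otimes F$. As $m$ varies, they are the generic representations linked to $(y,\lambda+b)$ with $b\in\Z_{\geq0}^k$. So $0$ is exceptional if and only if $y$ has the same eigenvalues on $V_{\sigma_2}^\vee$ and $V_{\sigma_1}$, with multiplicities, and
\[
\dim F_aV_{\sigma_2}^\vee\leq\dim F_aV_{\sigma_1}\qquad\text{for all }a .
\]

A bijective morphism $V_{\sigma_2}^\vee\to V_{\sigma_1}$ implies these conditions. Conversely, assume them, and identify the two spaces compatibly with $y$. The pairs of filtrations $F'\subset F$ of the two given types form a tower of Grassmann bundles over a flag variety. This variety is irreducible, and by homogeneity it maps onto the flag varieties of both $F'$ and $F$. Hence both filtrations can be chosen generic.
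\end{proof}

\begin{proof}[Proof of Theorem~\ref{RS}]
After twisting $\pi_1$, we may assume that $s_0=0$. Put $V_i=V_{\pi_i}$ and $\cT=\cT(V_1,V_2)$. For $t\in\cT$, let $V_i(t)\subset V_i$ be the smallest subspaces with $t\in V_1(t)\otimes V_2(t)$. They are $y$-stable, and $t$ is a nondegenerate element of $\cT(V_1(t),V_2(t))$.

Let $(\sigma_1,\sigma_2)$ be a pair of irreducible generic representations of $G_k$, with $k\geq1$, and put
\[
\cT_{\sigma_1,\sigma_2}=\{t\in\cT\mid V_i(t)\cong V_{\sigma_i}\text{ for }i=1,2\}.
\]
By Proposition~\ref{deriv} and Lemma~\ref{exc}, this set is nonempty exactly when the pair occurs in the maximum. In that case, the map $t\mapsto(V_1(t),V_2(t))$ and \eqref{RSpole} give
\[
\dim\cT_{\sigma_1,\sigma_2}=\pord_0L(s,\sigma_1\times\sigma_2)+e(\pi_1,\sigma_1)+e(\pi_2,\sigma_2).
\]
It remains to show that one of these sets is dense in $\cT$ when $\cT\neq0$.

Partition $\cT$ into locally closed subsets according to the types of $V_1(t)$ and $V_2(t)$. Let $\cT'$ be the dense piece, and fix $t\in\cT'$. Keeping $y$ and $t$ fixed, let $\Omega$ be the variety of pairs of filtrations on $V_1,V_2$ for which $t\in F_0(V_1\otimes V_2)$ and the types of $V_i$ and $V_i(t)$ are unchanged.

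Restriction to the $V_i(t)$ maps $\Omega$ onto the tower of Grassmann bundles in the proof of Lemma~\ref{exc}. This map is a fibration whose fibres are homogeneous under a connected group. So $\Omega$ is irreducible. The genericity of each of the four spaces $V_i$, $V_i(t)$ is a nonempty open condition on $\Omega$, and hence all four hold at some point. At that point the new filtered spaces $V_i$ are isomorphic to the old ones. We obtain $t'\in\cT'$ with $V_1(t')$ and $V_2(t')$ generic. This is an open condition on $\cT'$, so the corresponding set $\cT_{\sigma_1,\sigma_2}$ is dense.
\end{proof}

If $\pi$ is in general position, then $y$ has distinct eigenvalues on $V_\pi$. All the $Y_\sigma$ are then finite, and $e(\pi,\sigma)=0$. The following example shows that the terms $e(\pi_i,\sigma_i)$ cannot be omitted in general.

\begin{example}\label{counter}
Let $\pi_1=1\times|\cdot|^2$ and $\pi_2=1\times|\cdot|^u$, with $u\notin\Z$. Both are irreducible and generic. On $V_{\pi_1}$ we have $y=1$, and $\mathbb P^1$ is divided into a point and an affine line. By Theorem~\ref{main},
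\[
\pi_1^{(1)}=1\oplus|\cdot|^2,\qquad\pi_2^{(1)}=1\oplus|\cdot|^u .
\]
By Lemma~\ref{exc}, the pair $(\pi_1,\pi_2)$ has no exceptional pole, since $y$ is scalar on $V_{\pi_1}$ but not on $V_{\pi_2}$. The $L$-functions of pairs of characters have simple poles. The l.c.m.\ of the inverse exceptional $L$-factors therefore has only simple zeros. However,
\[
L(s,\pi_1\times\pi_2)=\Gamma_\R(s)\,\Gamma_\R(s+2)\,\Gamma_\R(s+u)\,\Gamma_\R(s+u+2)
\]
has a double pole at $s=-2$. The missing order is $e(\pi_1,|\cdot|^2)=1$, the dimension of the affine line.
\end{example}

\end{document}
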